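\documentclass[11pt]{article}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.}\ }{\hfill$\blacksquare$\bigskip}

\begin{document}

\title{Beating the greedy algorithm with few probes\\ requires almost linear memory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For large $d$, the random graph $G_{n,d/n}$ has independent sets of size roughly $2\frac{\ln d}{d}n$, and the greedy algorithm finds one of half that size. We determine, as $d\to\infty$, the exponent of the memory needed to list an independent set of a given size, in increasing order, using $n^{1+o(1)}$ adaptive probes. Below the greedy size, $O(\log n)$ bits suffice. Above it, the exponent jumps to $1$, which is the cost of storing the whole graph. Specifically, for all $\eps,\gamma\in(0,1)$ and all large $d$, no algorithm with $n^{1-\gamma}$ bits of memory and $n^{1+\gamma^2/8}$ probes is likely to list an independent set of size $(1+\eps)\frac{\ln d}{d}n$. The bound is unconditional. It applies to general randomized branching programs, which may read the entire graph polynomially many times and need not be local, online or stable.
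\end{abstract}

\section{Introduction}\label{sec:intro}

Suppose that an algorithm sees a random graph $G\sim G_{n,d/n}$ on the vertex set $[n]$ only through probes, and has to print an independent set of size at least $\alpha\frac{\ln d}{d}n$. Here $d$ is a large constant and $n\to\infty$. With high probability (w.h.p.) such a set exists if $\alpha<2$, and does not if $\alpha>2$~\cite{Frieze}. The greedy algorithm reaches every $\alpha<1$, and whether an efficient algorithm can reach some $\alpha>1$ is the sparse form of a question of Karp~\cite{Karp}. Can one prove that the problem becomes harder at $\alpha=1$, assuming nothing about how the algorithm computes and bounding only its resources?

Feige, Gamarnik, Neeman, R\'acz and Tetali~\cite{FGNRT} approached Karp's question for cliques in $G_{n,1/2}$ by charging for probes and leaving computation free. This gives unconditional bounds, but it does not single out the greedy threshold. As they observed, $O(n)$ probes already beat the greedy algorithm by a factor of $3/2$, since one can store a subgraph and search it exhaustively. Moreover, counting probes says nothing once the algorithm can afford to read its input. In this paper we also charge for memory. For sparse graphs this recovers the greedy threshold exactly, even when there are many more probes than are needed to read the graph.

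We use the general branching program model. A deterministic algorithm with $S$ bits of memory has at most $2^S$ states; we always assume that $S\ge\log_2 n$. In each step it makes one probe, chosen as a function of its state. The state and the answer determine the next state, and also at most one vertex to be printed on a write-only output. All these functions are arbitrary. A randomized algorithm is a distribution over deterministic ones, so random bits are free and can be reread. We consider two kinds of probes. A \emph{vertex probe} returns the entire neighborhood of a vertex, and a \emph{pair probe} returns one entry of the adjacency matrix. Up to constant factors, a random access machine with read-only input, running time $T$ and $S$ bits of work space is such an algorithm with $T$ probes. Unless we say otherwise, the independent set is to be printed in increasing order.

\begin{remark}
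This output convention covers every machine that writes the indicator vector of its solution on a one-way output tape. By relabeling, any order chosen independently of $G$ may be used instead. The order of the \emph{probes} is unrestricted. By complementation, all our results for pair probes are also results about finding cliques in $G_{n,1-d/n}$.
\end{remark}

Let $s_\star(\alpha,d)$ be the infimum of the $s>0$ with the following property: for every $\delta>1$ and all large $n$, some algorithm with $n^s$ bits of memory and at most $n^\delta$ vertex probes prints an independent set of size at least $\alpha\frac{\ln d}{d}n$ with probability at least $1/2$. Our main result is that this exponent jumps at the greedy threshold from its smallest possible value to its largest.

\begin{thm}\label{thm:main}
If $0<\alpha<1$, then $s_\star(\alpha,d)=0$ for all large $d$. If $1<\alpha<2$, then
\[
\lim_{d\to\infty}s_\star(\alpha,d)=1.
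\]
\end{thm}

The upper bounds on $s_\star$ come from two simple algorithms, given in Section~\ref{sec:algorithms}. The lower bound is proved in Section~\ref{sec:lower}. It follows from a family of time--space tradeoffs (Theorem~\ref{thm:quant}): for every $\alpha>1$, every integer $q\ge1$ and all large $d$, an algorithm that succeeds with $T\ge n$ vertex probes must have
\[
(T/n)^{2q-1}\,S\ \ge\ n^{\frac{q}{q+1}-o(1)}.
\]
For pair probes the same holds with $T/n^2$ in place of $T/n$. In particular, with $n^{1-\gamma}$ bits of memory one needs $n^{1+\gamma^2/8}$ vertex probes or $n^{2+\gamma^2/8}$ pair probes (Corollary~\ref{cor:explicit}).

The difficulty is that these algorithms can be completely unstable. An algorithm may hash the graph and use the hash as its random seed, so that changing one edge changes the entire output. With $n^{1-\gamma}$ bits it can maintain many such seeds, shared in complicated ways among different parts of the output. So we do not try to show that nearby inputs have nearby outputs. We show instead that, with a probability that is small but not too small, the \emph{union} of the outputs on two nearby inputs spans few edges. One can then walk from one output to the other through sparse sets, and this is enough to contradict an overlap gap property.

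These bounds are polynomial, and they do not settle Karp's question for polynomial time. Two more accessible problems also remain. Is $TS\ge n^{2-o(1)}$ necessary when $\alpha>1$? And does Theorem~\ref{thm:main} hold if the order of the output may depend on $G$? For such orders we prove only the case $q=1$ of the tradeoff (Proposition~\ref{prop:unordered}).

\subsection{Related work}

The bounds of~\cite{FGNRT} were improved in~\cite{ABHM,FF,CP}. Roy Choudhury and Rao~\cite{RR} recently solved the problem, showing that for $1\le\delta<2$ the largest clique that $n^\delta$ pair probes can find in $G_{n,1/2}$ has size $(1+\delta/2+o(1))\log_2 n$. In all of these works memory is unlimited and most of the input is never read.

Lower bounds at the greedy threshold are known for several structured classes of algorithms. Gamarnik and Sudan~\cite{GS} introduced the overlap gap method for local algorithms, and Rahman and Vir\'ag~\cite{RV} obtained the sharp threshold for that class. Gamarnik, Jagannath and Wein~\cite{GJW} extended the method to low-degree polynomials and shallow circuits. For polynomials, Wein~\cite{Wein} reached the greedy threshold, and Huang and Sellke~\cite{HS} showed that the success probability tends to zero. Gamarnik, K{\i}z{\i}lda\u{g} and Warnke~\cite{GKW} treated online algorithms. Each of these arguments uses a stability property or an online restriction that is built into the class. An overlap gap does not by itself imply computational hardness~\cite{LS}. Our Theorem~\ref{thm:ogp} is an adaptation of Wein's forbidden structure to sets that span a few edges, combined with positive correlation along a reversible chain as in~\cite{HS}.

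Cutting a computation into phases and recording the state at the start of each is the method of Borodin and Cook~\cite{BC}; see also~\cite{Beame}. It normally continues by showing that a short phase cannot produce many correct outputs. That step is not available here, since a small piece of an independent set is easy to produce. Our substitute is Theorem~\ref{thm:decouple}, which is the main new ingredient. Its proof uses the pinning argument of Montanari~\cite{Montanari} and of Raghavendra and Tan~\cite{RT}. It also uses a change of measure, in the spirit of the decompositions of Austin~\cite{Austin} and Eldan~\cite{Eldan}, to enforce an inequality of the kind called entropic independence in~\cite{AJKPV}.

\section{Algorithms}\label{sec:algorithms}

Throughout, $p=d/n$. Asymptotic notation refers to $n\to\infty$, and implied constants may depend on $d$ and on the other fixed parameters.

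\subsection{Logarithmic memory}

The first algorithm is a local simulation of the greedy algorithm, as in Nguyen and Onak~\cite{NO}.

\begin{lemma}\label{lem:greedy}
Let $0<\alpha<1$ and let $d$ be large. An algorithm with $O(\log n)$ bits of memory, and with $O(n)$ vertex probes or $O(n^2)$ pair probes, prints an independent set of size at least $\alpha\frac{\ln d}{d}n$ with probability at least $0.9$.
\end{lemma}

\begin{proof}
Split $[n]$ into $\lceil d\rceil$ intervals of nearly equal length, called layers. Select a vertex if it has no neighbor in its own layer and no selected neighbor in an earlier layer. The selected vertices form an independent set.

Expose the layers in order, and suppose that fewer than $\alpha\frac{\ln d}{d}n$ vertices have been selected so far. Each vertex of the next layer is then selected with probability at least $(1-o(1))d^{-\alpha}/e$. For two vertices of this layer, the probability that both are selected is the product of their probabilities divided by $1-p$. By Chebyshev's inequality, w.h.p.\ at least a $d^{-\alpha}/3$ fraction of the layer is selected. Since $d^{-\alpha}/3>\alpha\frac{\ln d}{d}$ for large $d$, the required size is reached w.h.p.

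The algorithm goes through $v=1,\ldots,n$ and decides recursively whether $v$ is selected. The recursion stack holds at most $\lceil d\rceil$ vertices. Each call corresponds to a path from $v$ along which the layers strictly decrease. Such a path is determined by its vertex set, so the expected number of calls for $v$ is at most $\sum_b\binom nb p^b\le e^d$. A call costs $O(1)$ vertex probes, including the probe that resumes its parent, or $O(n)$ pair probes. We abort after $20e^dn$ calls, which happens with probability at most $1/20$.
\end{proof}

\subsection{Nearly linear memory}

\begin{lemma}\label{lem:store}
Let $0<\alpha<2$ and let $d$ be large. An algorithm with $O(n\log n)$ bits of memory, and with $O(n)$ vertex probes or $O(n^2)$ pair probes, w.h.p.\ prints an independent set of size at least $\alpha\frac{\ln d}{d}n$.
\end{lemma}

\begin{proof}
Store the list of edges, aborting in the unlikely case that there are more than $dn$ of them. As computation is free, the algorithm can then print a maximum independent set. By~\cite{Frieze}, this set is large enough w.h.p.
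\end{proof}

\section{Lower bounds}\label{sec:lower}

From now on $0<\eps\le1$ is fixed and
\[
k=\left\lceil(1+\eps)\frac{\ln d}{d}\,n\right\rceil .
\]
Entropy $H$, mutual information $I$ and relative entropy $D$ are measured in nats. Given an integer $B\le n$, we split $[n]$ into intervals $V_1,\ldots,V_B$ of nearly equal length, called \emph{blocks}.

\begin{definition}\label{def:balanced}
A \emph{$t$-star} in a graph $F$ on $[n]$ is a sequence $(v,u_1,\ldots,u_t)$ of distinct vertices in which every $u_a$ is adjacent to $v$. Its \emph{center} is $v$, and its \emph{type} $\tau\in[B]^{t+1}$ lists the blocks of its vertices. Let $N_t(\tau)$ be the number of $t$-stars of type $\tau$. We call $F$ \emph{$q$-balanced} if its maximum degree is at most $\ln n$ and
\[
\sum_{\tau}N_t(\tau)^2\le\frac{n^2\ln n}{B^{t+1}}\qquad\text{for } t\in\{1,q\}.
\]
\end{definition}

This property is preserved by deleting edges. The next theorem concerns a random independent set whose restrictions to the blocks have low entropy. It says that, after a cheap change of measure, two independent samples have few edges between them.

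\begin{thm}\label{thm:decouple}
Fix an integer $q\ge1$ and $c>0$. Let $B\ge n^c$, and let $F$ be $q$-balanced. Let $\mu$ be a probability measure on a finite set $\Omega$, and let $X$ map $\Omega$ to independent $k$-sets of $F$. Suppose that $H_0,A>0$ satisfy
\begin{equation}\label{eq:hyp}
\sum_{j=1}^B H_\mu(X\cap V_j)\le H_0
\qquad\text{and}\qquad
H_0^{2q}\le n^{-c}A^{2q-1}B^{q+1}.
\end{equation}
Then there is a probability measure $\nu$ on $\Omega$ with $D(\nu\|\mu)\le 2A$ and
\[
\sum_{uv\in E(F)}\nu(u\in X)\,\nu(v\in X)\le 2qk+o(n).
\]
The error term depends only on $n$, $q$ and $c$.
\end{thm}

For comparison, two random $k$-sets are joined by order $k\ln d$ edges, so the conclusion is strong when $\ln d$ is much larger than $q$.

Our second tool says that this behavior is very rare for nearby random graphs. Let $\cG$ be any family of graphs on $[n]$, and let $X$ assign to each $G\in\cG$ an independent $k$-set $X(G)$ of $G$. Call $G$ and $G'$ \emph{$C$-linked} if both belong to $\cG$ and the set $X(G)\cup X(G')$ spans at most $Ck$ edges in each of them. An \emph{$\eta$-resampling} of $G$ is obtained by choosing each pair of vertices independently with probability $\eta$, and redrawing the chosen pairs with edge probability $p$.

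\begin{thm}\label{thm:ogp}
For every $C\ge1$ there is $d_0=d_0(\eps,C)$ such that the following holds for fixed $d\ge d_0$ and large $n$. Let $1/n\le\eta\le1$, let $G\sim G_{n,p}$, and let $G'$ be an $\eta$-resampling of $G$. Then, for every $\cG$ and $X$,
\[
\P(G\text{ and }G'\text{ are $C$-linked})\le\exp(-\eps^2\eta k/80).
\]
\end{thm}

The proofs of these two theorems are postponed to Sections~\ref{sec:decouple} and~\ref{sec:ogp}. We first use them to prove the tradeoff.

\begin{thm}\label{thm:quant}
For every integer $q\ge1$ there is $d_0=d_0(\eps,q)$ such that the following holds for fixed $d\ge d_0$ and fixed $\xi>0$. Suppose that $r\ge1$ and $S$ satisfy
\begin{equation}\label{eq:tradeoff}
r^{2q-1}S\le n^{\frac q{q+1}-\xi}.
\end{equation}
Then every algorithm with $S$ bits of memory that makes at most $rn$ vertex probes, or at most $rn^2$ pair probes, prints an independent set of $G\sim G_{n,p}$ of size at least $k$ with probability $o(1)$.
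\end{thm}

\begin{proof}
Suppose that for infinitely many $n$ some such algorithm succeeds with probability at least a constant $\rho>0$. By averaging, we may take it to be deterministic. Let $\cG$ be the set of graphs on which it succeeds, and for $G\in\cG$ let $X(G)$ consist of the first $k$ vertices printed. Set
\[
B=\lfloor n^{1/(q+1)}\rfloor,\qquad \eta=\frac{BS}{rn},\qquad A=\frac{\eta n}{\ln n}.
\]
By~\eqref{eq:tradeoff} we have $r\le B$ and $BS\le n^{1-\xi}$. Hence $\eta n\ge S\to\infty$ and $\eta\le n^{-\xi}$.

\medskip
\textbf{Step 1: the graph is balanced.}
Let $t\in\{1,q\}$. The sum $\sum_\tau N_t(\tau)^2$ counts ordered pairs of $t$-stars of the same type. The expected number of vertex-disjoint such pairs is at most
\[
n^{t+1}(2n/B)^{t+1}p^{2t}=O(n^2/B^{t+1}).
\]
Two intersecting stars form a connected graph of bounded size, so the expected number of intersecting pairs is $O(n)$. This is also $O(n^2/B^{t+1})$, because $B^{q+1}\le n$. The maximum degree of $G$ is w.h.p.\ at most $\ln n$. So by Markov's inequality, $G$ is $q$-balanced w.h.p.

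\medskip
\textbf{Step 2: phases.}
For $G\in\cG$ let $X_j=X(G)\cap V_j$. \emph{Phase $j$} runs from the step that prints the first vertex of $X_j$ to the step that prints the last one, and is empty if $X_j$ is empty. The phases are disjoint, and phase $j$ prints exactly $X_j$. Let $T_j$ be its length, and let $E_j$ be the set of edges of $G$ that appear in the answers to its probes. We claim that, outside an event of probability $o(1)$,
\begin{equation}\label{eq:seen}
\sum_j|E_j|\le rn\ln n+2BS.
\end{equation}
For vertex probes this follows from the degree bound. For pair probes, fix a state, run the algorithm on $G$ from that state, and let $y_1,y_2,\ldots\in\{0,1\}$ be the answers for the distinct pairs that it probes. Each answer has conditional mean $p$, so $\exp(\sum_{a\le t}(y_a-2p))$ is a supermartingale. Hence the probability that $\sum_{a\le t}y_a\ge 2pt+2S$ for some $t$ is at most $e^{-2S}$. By a union bound over the $2^S$ states, w.h.p.\ $|E_j|\le 2pT_j+2S$ for every $j$. This gives~\eqref{eq:seen}.

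\medskip
\textbf{Step 3: hiding a few pairs.}
Let $R$ contain each pair of vertices with probability $\eta$, independently of the other pairs and of $G$. Let $F$ be $G$ with the edges in $R$ deleted, and let $Y=(R,F)$. Write $\mu_Y$ for the law of $G$ given $Y$. Let $\cE$ be the event that
\[
G\in\cG,\qquad G\text{ is $q$-balanced},\qquad |E(G)\cap R|\le k,\qquad \sum_j|E_j\cap R|\le BS\ln^2n .
\]
The expectation of $|E(G)\cap R|$ is $o(n)$. Given a graph $G\in\cG$ that satisfies~\eqref{eq:seen}, the expectation of the last sum is at most $BS(\ln n+2)$. Hence $\P(\cE)\ge\rho-o(1)$. It follows that, with probability at least $\rho/3$, the value of $Y$ satisfies $\P(\cE\mid Y)\ge\rho/2$. Fix such a $Y$, and let $\mu$ be the law of $G$ given $Y$ and $\cE$. The graph $F$ is $q$-balanced, and $X(G)$ is independent in $F$ for every $G$ in the support of $\mu$.

Given $Y$, the set $X_j$ can be recovered from the state at the start of phase $j$, the length $T_j$, and the set $E_j\cap R$. Indeed, it suffices to simulate the phase on $F$ with the edges of $E_j\cap R$ added. This is a subgraph of $G$ that contains $E_j$, so every probe receives its true answer. The description has a prefix-free encoding with $S+O((1+|E_j\cap R|)\ln n)$ bits. Therefore, for large $n$,
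\begin{equation}\label{eq:entropy}
\sum_jH_\mu(X_j)\le H_0:=BS\ln^4n .
\end{equation}

\medskip
\textbf{Step 4: linking two inputs.}
By~\eqref{eq:tradeoff},
\[
\frac{H_0^{2q}}{A^{2q-1}B^{q+1}}=\frac{r^{2q-1}S}{B^q}\,(\ln n)^{10q-1}\le n^{-\xi+o(1)}.
\]
So Theorem~\ref{thm:decouple} applies on the support of $\mu$, with $c=\min\{\xi/2,1/(q+2)\}$. The resulting measure $\nu$ satisfies
\[
D(\nu\|\mu_Y)=D(\nu\|\mu)-\ln\P(\cE\mid Y)\le 2A+\ln(2/\rho).
\]
Draw $G$ and $G'$ independently from $\nu$. An edge of $F$ inside $X(G)\cup X(G')$ has one end in each of the two sets. The expected number of such edges is thus at most $4qk+o(n)\le5qk$, and with probability at least $1/2$ there are at most $10qk$ of them. Each of $G$ and $G'$ has at most $k$ edges outside $F$. Hence the set $\mathcal L$ of $(10q+1)$-linked pairs has $\nu^{\otimes2}(\mathcal L)\ge1/2$.

Applying the data processing inequality to the indicator of $\mathcal L$ gives
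\[
\nu^{\otimes2}(\mathcal L)\,\ln\frac1{\mu_Y^{\otimes2}(\mathcal L)}\le 2D(\nu\|\mu_Y)+\ln2 ,
\]
so $\mu_Y^{\otimes2}(\mathcal L)\ge\exp(-8A-O(1))$. Now average over $Y$. Two graphs drawn independently given $Y$ are distributed as a sample from $G_{n,p}$ and its $\eta$-resampling. They are therefore $(10q+1)$-linked with probability at least
\[
\frac\rho3\exp(-8A-O(1))=\exp(-o(\eta n)).
\]
Since $k=\Theta(n)$, this contradicts Theorem~\ref{thm:ogp} when $d$ is large in terms of $\eps$ and $q$.
\end{proof}

\subsection{Decoupling the blocks: an entropy problem}\label{sec:decouple}

Here we prove Theorem~\ref{thm:decouple}. For each pair of blocks we define a short random message that accounts for the correlations along the edges between them. We then show that the messages on the different edges at a vertex explain, in total, at most about $4q$ times the variance of that vertex, however large its degree is.

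A \emph{channel} on $\Omega$ is a finitely valued random variable generated from $\omega\in\Omega$ by a fixed rule, possibly using fresh randomness.

\begin{lemma}\label{lem:tilt}
Let $\mu$ be a probability measure on a finite set $\Omega$, let $(\sigma_a)$ be a finite family of channels, and let $c_a\ge0$. There is a probability measure $\nu$ such that
\[
D(\nu\|\mu)+\sum_ac_aI_\nu(\omega;\sigma_a)\le\sum_ac_aI_\mu(\omega;\sigma_a),
\]
and such that every finitely valued $U$, jointly distributed with $\omega\sim\nu$, satisfies
\[
\sum_ac_aI(U;\sigma_a)\le I(U;\omega).
\]
Here each $\sigma_a$ is conditionally independent of $U$ given $\omega$.
\end{lemma}

\begin{proof}
The function $\Phi(\nu)=D(\nu\|\mu)+\sum_ac_aI_\nu(\omega;\sigma_a)$ is continuous on the simplex of probability measures on the support of $\mu$. Let $\nu$ minimize it. The first claim is that $\Phi(\nu)\le\Phi(\mu)$. For the second, let $\nu_U$ be the law of $\omega$ given $U$. By the chain rule,
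\[
\E\, D(\nu_U\|\mu)=D(\nu\|\mu)+I(U;\omega),\qquad
\E\, I_{\nu_U}(\omega;\sigma_a)=I_\nu(\omega;\sigma_a)-I(U;\sigma_a).
\]
So the second claim is that $\E\,\Phi(\nu_U)\ge\Phi(\nu)$, which holds by minimality.
\end{proof}

We also need a simple fact. If a pair $(U,W)$ of random variables never falls in a set $\mathcal A$, and $\mathcal A$ has probability $\beta$ under the product of their laws, then
\begin{equation}\label{eq:avoid}
\beta\le-\ln(1-\beta)\le I(U;W).
\end{equation}
This is the data processing inequality for the indicator of $\mathcal A$.

\bigskip
\begin{proof}[Proof of Theorem~\ref{thm:decouple}]
Write $X_j=X\cap V_j$, and let $x_v$ be the indicator of $v\in X$. Set
\[
w=n^{c/(2q)},\qquad\theta=\frac A{H_0},\qquad m_0=\frac{wA}{\theta^2B^2},\qquad m=\lceil m_0\rceil,\qquad\lambda=\frac{w}{\theta^2B}.
\]
By~\eqref{eq:hyp},
\begin{equation}\label{eq:zeta}
m_0\lambda^{q-1}=\frac{w^qH_0^{2q}}{A^{2q-1}B^{q+1}}\le n^{-c/2}.
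\end{equation}

\medskip
\textbf{Step 1: the messages and the measure.}
For $i<j$, let $F_{ij}$ be the set of edges of $F$ between $V_i$ and $V_j$. Define a channel $\sigma_{ij}=\sigma_{ji}$ as follows. Choose $a$ uniformly from $\{0,\ldots,m-1\}$, and choose $a$ independent uniform edges of $F_{ij}$. Report these edges, together with the values $x_u$ at their ends $u\in V_i$. If $F_{ij}$ is empty, or if $i=j$, let $\sigma_{ij}$ be constant. Under any law of $\omega$,
\begin{equation}\label{eq:short}
I(\omega;\sigma_{ij})\le(m-1)\ln2\le m_0.
\end{equation}

Apply Lemma~\ref{lem:tilt} to the channels $X_j$, each with weight $\theta$, and the channels $\sigma_{ij}$ for $i<j$, each with weight $1/(\lambda B)$. Since $\theta H_0+Bm_0/\lambda=2A$, we obtain a measure $\nu$ with
\begin{equation}\label{eq:cost}
D(\nu\|\mu)+\theta\sum_jH_\nu(X_j)\le2A.
\end{equation}
From now on $\omega\sim\nu$. For every $U$, the lemma also gives
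\begin{align}
\theta\sum_{j}I(U;X_j)&\le I(U;\omega),\label{eq:blocks}\\
\frac1B\sum_{i}I(U;\sigma_{ij})&\le\lambda\, I(U;\omega)\qquad\text{for each } j.\label{eq:contract}
\end{align}
Take $U=X_i$ in~\eqref{eq:blocks}, sum over $i$, and use~\eqref{eq:cost}. This yields
\begin{equation}\label{eq:pairs}
\frac1{B^2}\sum_{i,j}I(X_i;X_j)\le\frac{2A}{\theta^2B^2}\le\frac{2m}w.
\end{equation}

Balance lets us pass from averages over types to sums over stars. If $t\in\{1,q\}$ and $\psi:[B]^{t+1}\to[0,1]$ has average $\bar\psi$, then by the Cauchy--Schwarz inequality
\begin{equation}\label{eq:types}
\sum_\tau N_t(\tau)\psi(\tau)\le n\sqrt{\bar\psi\ln n}.
\end{equation}
This holds for every $\psi$, so it does not matter that $\nu$ depends on $F$.

\medskip
\textbf{Step 2: the messages account for the edges.}
Fix $i<j$ with $F_{ij}\ne\emptyset$. For $uv\in F_{ij}$ put
\[
\beta_{uv}=\E\big[\E(x_u\mid\sigma_{ij})\,\E(x_v\mid\sigma_{ij})\big]\in[0,1].
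\]
As $x_ux_v=0$ always, \eqref{eq:avoid} gives $\beta_{uv}\le I(x_u;x_v\mid\sigma_{ij})$. For any edges $u_1v_1,\ldots,u_mv_m$ of $F_{ij}$ with $u_a\in V_i$, the chain rule gives
\[
\sum_{a=1}^mI(x_{u_a};x_{v_a}\mid x_{u_1},\ldots,x_{u_{a-1}})\le I(x_{u_1},\ldots,x_{u_m};X_j)\le I(X_i;X_j).
\]
If these edges are independent and uniform, the left side has expectation $m$ times the average of $I(x_u;x_v\mid\sigma_{ij})$ over $F_{ij}$. So the average of $\beta_{uv}$ over $F_{ij}$ is at most $\min\{1,I(X_i;X_j)/m\}$. By~\eqref{eq:pairs} and~\eqref{eq:types},
\begin{equation}\label{eq:beta}
\sum_{i<j}\ \sum_{uv\in F_{ij}}\beta_{uv}\le n\sqrt{2\ln n/w}=o(n).
\end{equation}

Let $P_{ij}$ be the Markov operator on $L^2(\nu)$ that generates $\sigma_{ij}$ from $\omega$, and then redraws $\omega$ from its conditional law given $\sigma_{ij}$. It preserves $\nu$, and
\[
\langle f,P_{ij}g\rangle=\E\big[\E(f\mid\sigma_{ij})\,\E(g\mid\sigma_{ij})\big].
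\]
Thus $P_{ij}$ is a positive semidefinite contraction. Write $\nu_v=\E x_v$ and $f_v=x_v-\nu_v$, so that $|f_v|\le1$ and $\|f_v\|^2\le\nu_v$. For $uv\in F_{ij}$ we have $\beta_{uv}=\nu_u\nu_v+\langle f_u,P_{ij}f_v\rangle$, and hence
\begin{equation}\label{eq:edge}
\nu_u\nu_v\le\beta_{uv}+\tfrac12\langle f_u,P_{ij}f_u\rangle+\tfrac12\langle f_v,P_{ij}f_v\rangle.
\end{equation}
Let $j(v)$ be the index of the block of $v$, and put $Q_v=\sum_{u:\,uv\in E(F)}P_{j(u)j(v)}$. It remains to bound $\langle f_v,Q_vf_v\rangle$ for most $v$.

\medskip
\textbf{Step 3: no information survives $q$ typical messages.}
Let $\Delta=\ln n$ and $\ell=\lceil q\log_2\Delta\rceil$. Then $\Delta^q\le2^\ell$ and $\Delta^\ell=n^{o(1)}$. A \emph{pattern} is a word $\pi=(\pi_1,\ldots,\pi_b)$ over $[q]$, of length $b\le\ell$, in which all the letters occur and their first occurrences are in the order $1,\ldots,q$. There are at most $\ell q^\ell=n^{o(1)}$ patterns.

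Given a pattern $\pi$ and a type $\tau=(j,i_1,\ldots,i_q)$, consider the Markov chain $Z_0,\ldots,Z_b$ on $\Omega$ that starts from $\nu$ and takes its $a$-th step according to $P_{i_{\pi_a}j}$. Every $Z_a$ has law $\nu$. Let $J_a=I(Z_0;Z_a)$, and let $J(\pi,\tau)=J_b$.

By data processing the sequence $J_a$ is nonincreasing, and $J_1\le m_0$ by~\eqref{eq:short}. Suppose that the letter $h\ge2$ first occurs in position $a$. The joint law of $(Z_0,Z_{a-1})$ then depends only on $j,i_1,\ldots,i_{h-1}$. Also, $J_a$ is at most the mutual information between $Z_0$ and the message $\sigma_{i_hj}$ generated from $Z_{a-1}$. So~\eqref{eq:contract}, with $U=Z_0$ and $\omega=Z_{a-1}$, shows that the average of $J_a$ over $i_h\in[B]$ is at most $\lambda J_{a-1}$. There are $q-1$ such positions. By~\eqref{eq:zeta}, the average of $J(\pi,\tau)$ over all types is therefore at most $n^{-c/2}$.

Call a type \emph{bad} if $J(\pi,\tau)>n^{-c/4}$ for some pattern $\pi$. By Markov's inequality, the fraction of bad types is at most $n^{-c/4+o(1)}$. Call a vertex \emph{bad} if it is the center of a $q$-star of bad type, and \emph{good} otherwise. By~\eqref{eq:types} there are at most $n^{1-c/8+o(1)}$ bad vertices. By the degree bound, they meet $o(n)$ edges.

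\medskip
\textbf{Step 4: the sum at a good vertex.}
Let $v$ be good. Expand $\langle f_v,Q_v^\ell f_v\rangle$ as a sum over words of length $\ell$ in the neighbors of $v$. At most $\Delta^qq^\ell\le(2q)^\ell$ words contain fewer than $q$ distinct neighbors, and each of them contributes at most $\|f_v\|^2$.

Consider any other word. It contributes $\E[f_v(Z_0)f_v(Z_\ell)]$, where $Z$ is the chain that starts from $\nu$ and follows the operators of the word. The first $q$ distinct neighbors in the word form a $q$-star with center $v$, whose type is not bad. The prefix of the word that ends at the first occurrence of the $q$-th of them defines a pattern. Hence $I(Z_0;Z_\ell)\le n^{-c/4}$. Since $f_v$ has mean zero and $|f_v|\le1$, Pinsker's inequality bounds the contribution of the word by $\sqrt2\,n^{-c/8}$. There are at most $\Delta^\ell=n^{o(1)}$ words, so
\[
\langle f_v,Q_v^\ell f_v\rangle\le(2q)^\ell\|f_v\|^2+o(1),
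\]
uniformly over good $v$. For $y\ge0$ we have $y\le2q+y^\ell/(2q)^{\ell-1}$. Applying this to the eigenvalues of $Q_v$ gives
\begin{equation}\label{eq:vertex}
\langle f_v,Q_vf_v\rangle\le4q\|f_v\|^2+o(1)\le4q\nu_v+o(1).
\end{equation}

Finally, by~\eqref{eq:types}, at most $n\sqrt{\ln n/B}=o(n)$ edges lie inside blocks. For these edges, and for those that meet a bad vertex, we use $\nu_u\nu_v\le1$. We sum~\eqref{eq:edge} over the remaining edges, and apply~\eqref{eq:beta} and~\eqref{eq:vertex}:
\[
\sum_{uv\in E(F)}\nu_u\nu_v\le\frac12\sum_{v\text{ good}}\langle f_v,Q_vf_v\rangle+o(n)\le2q\sum_v\nu_v+o(n)=2qk+o(n).
\]
Together with~\eqref{eq:cost}, this proves the theorem.
\end{proof}

\subsection{Linked pairs are rare}\label{sec:ogp}

\begin{proof}[Proof of Theorem~\ref{thm:ogp}]
Set
\[
M=\lceil18/\eps^2\rceil,\qquad a=\lceil\eps k/2\rceil,\qquad h=2\lceil1/\eta\rceil,\qquad L=Mh\le\frac{80}{\eps^2\eta}.
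\]
Let $G_0\sim G_{n,p}$, and let $G_{t+1}$ be an $\eta$-resampling of $G_t$ for $0\le t<L$. This chain is stationary and reversible, and different pairs of vertices evolve independently. Let $\mathcal A$ be the event that $G_t$ and $G_{t+1}$ are $C$-linked for every $t<L$.

Let $K$ be the transition kernel of the chain, multiplied by the indicator of being $C$-linked. It is self-adjoint on $L^2(G_{n,p})$. As $L$ is even, the spectral theorem and Jensen's inequality give
\[
\P(\mathcal A)=\langle1,K^L1\rangle\ge\langle1,K1\rangle^L=\P(G_0\text{ and }G_1\text{ are $C$-linked})^L.
\]
It therefore suffices to show that $\P(\mathcal A)\le e^{-k}$.

On $\mathcal A$, transform each $X(G_t)$ into $X(G_{t+1})$ by exchanging one vertex at a time, according to a fixed rule, without leaving their union. This gives a sequence of $k$-sets, each of which spans at most $Ck$ edges in some $G_t$. We scan the sequence and select sets $W_0,W_1,\ldots$, starting with $W_0=X(G_0)$. Let $U$ denote the union of the sets selected so far. We select the current set whenever it has exactly $a$ vertices outside $U$, and we stop once $W_M$ is selected. An exchange changes the number of vertices outside $U$ by at most one. So every scanned set that is not selected has at most $a-1\le k/2$ vertices outside $U$.

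\medskip
\textbf{Case 1: $W_M$ is never selected.}
Then for some $b\in[M]$ nothing is selected on the way from $X(G_{(b-1)h})$ to $X(G_{bh})$. The union $U$ at the start of this stretch has at most $Mk$ vertices, and it contains an independent set of $G_{bh}$ of size $\lceil k/2\rceil$. The set $U$ is a function of $G_0,\ldots,G_{(b-1)h}$; we take it to be empty if one of these graphs is not in $\cG$ or if the scan has already stopped. Given these graphs, the edges of $G_{bh}$ are independent, and each is present with probability at least $p(1-(1-\eta)^h)\ge p/2$. As $pk\ge\ln d$, the probability of this case is at most
\[
M\,2^{Mk}\exp\left(-\frac p2\binom{\lceil k/2\rceil}2\right)\le M\exp\left(Mk-\frac{k\ln d}{17}\right).
\]

\medskip
\textbf{Case 2: $W_M$ is selected.}
Then there are $k$-sets $W_0,\ldots,W_M$ and times $t_1,\ldots,t_M$ such that each $W_b$ with $b\ge1$ has exactly $a$ vertices outside the earlier sets, and spans at most $Ck$ edges in $G_{t_b}$. For large $d$ we have $\binom nk\le d^k$ and $\binom na\le d^a$. So the sets and the times can be chosen in at most
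\[
d^k\left(d^a\,2^{Mk}(L+1)\right)^M
\]
ways. Fix one choice. For each $b\ge1$, consider the $a(k-(a+1)/2)$ pairs in $W_b$ that meet its $a$ new vertices, and count those that are edges of $G_{t_b}$. No pair is considered for two values of $b$. The total count $N$ is therefore binomial. Since $(1+\eps)(1-\eps/4)\ge1+\eps/2$, we have
\[
\E N\ge(1+\eps/2-o(1))Ma\ln d .
\]
Choose $y=y(\eps)>0$ with $(1-e^{-y})(1+\eps/2)>1+\eps/3$. Then
\[
\P(N\le MCk)\le e^{yMCk}\,\E e^{-yN}\le\exp\big(yMCk-(1+\eps/3)Ma\ln d\big).
\]
We have $\eps Ma/3\ge3k$ and $\ln(L+1)=o(k)$. By a union bound, the probability of this case is at most $\exp(C'k-2k\ln d)$ for large $n$, where $C'$ depends only on $\eps$ and $C$.

If $d$ is large in terms of $\eps$ and $C$, the two cases together have probability at most $e^{-k}$.
\end{proof}

\subsection{Explicit tradeoffs}\label{sec:explicit}

Let $S=n^s$ with $0<s<1$. For large $d$, Theorem~\ref{thm:quant} rules out $n^\delta$ vertex probes, and $n^{\delta+1}$ pair probes, whenever
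\[
\delta<1+\max_{q\ge1}\ \frac1{2q-1}\left(\frac q{q+1}-s\right).
\]
The right side tends to $3/2$ as $s\to0$. It equals $5/4$ at $s=1/4$ and $19/18$ at $s=1/2$, and it exceeds $1$ for every $s<1$.

\begin{cor}\label{cor:explicit}
For every $\gamma\in(0,1)$ there is $d_0=d_0(\eps,\gamma)$ such that the following holds for fixed $d\ge d_0$. An algorithm with $n^{1-\gamma}$ bits of memory that makes at most $n^{1+\gamma^2/8}$ vertex probes, or at most $n^{2+\gamma^2/8}$ pair probes, prints an independent set of size at least $k$ with probability $o(1)$.
\end{cor}

\begin{proof}
Take $q=\lceil2/\gamma\rceil-1$ and $r=n^{\gamma^2/8}$. Then $2q-1<4/\gamma$ and $1/(q+1)\le\gamma/2$, so
\[
(2q-1)\frac{\gamma^2}8+1-\gamma<1-\frac\gamma2\le\frac q{q+1}.
\]
Thus~\eqref{eq:tradeoff} holds for some $\xi>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The case $\alpha<1$ is Lemma~\ref{lem:greedy}. Let $1<\alpha<2$ and $\gamma\in(0,1)$. For all large $d$, Lemma~\ref{lem:store} and Corollary~\ref{cor:explicit} with $\eps=\alpha-1$ give $1-\gamma\le s_\star(\alpha,d)\le1$.
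\end{proof}

\begin{remark}
The same lower bounds apply to beating the greedy coloring. Suppose that an algorithm prints the colors of the vertices $1,\ldots,n$ in order, using a palette of at most $\frac{d}{(1+\eps)\ln d}$ colors, and that the coloring is proper with probability bounded away from zero. Printing only the vertices of a randomly chosen color then gives an independent set of size at least $k$, again with probability bounded away from zero.
\end{remark}

We end by showing that the change in complexity at $\alpha=1$ is not caused by the output convention.

\begin{prop}\label{prop:unordered}
For $q=1$, Theorem~\ref{thm:quant} also holds for algorithms that print distinct vertices in an arbitrary order, provided that $d_0$ may depend on $\xi$.
\end{prop}

\begin{proof}
We follow the proof of Theorem~\ref{thm:quant}, where now $B=\lfloor\sqrt n\rfloor$. Define $X_1,\ldots,X_B$ by cutting the list of the first $k$ printed vertices into consecutive batches of size at most $\lceil k/B\rceil$. Let $C=\lceil10/\xi\rceil$. In place of balance we use the following property of $G$. Take any two $k$-sets, partitioned into such batches $(X_i)$ and $(X'_j)$, and any set of at most $n^{1-\xi/2}$ pairs $(i,j)$. Then $G$ has at most $Ck$ edges that join $X_i$ to $X'_j$ for one of these pairs.

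There are at most $n^{4k}2^n$ choices of the batches and the pairs. For each choice, the number of such edges is binomial with mean $O(n^{1-\xi/2})$, so it reaches $Ck$ with probability at most $(O(n^{-\xi/2}))^{Ck}\le n^{-5k}e^{O(n)}$. As $k=\Theta(n)$, the property holds w.h.p.

Steps 2 and 3 are unchanged, and give~\eqref{eq:entropy}. Apply Lemma~\ref{lem:tilt} to the channels $X_j$ alone, each with weight $\theta=A/H_0$. As in~\eqref{eq:pairs}, we obtain a measure $\nu$ with $D(\nu\|\mu)\le A$ and
\[
\sum_{i,j}I(X_i;X_j)\le\frac{A}{\theta^2}=BrS\ln^9n\le n^{1-\xi+o(1)}.
\]
Draw $G$ and $G'$ independently from $\nu$. By~\eqref{eq:avoid}, the probability that an edge of $F$ joins $X_i(G)$ to $X_j(G')$ is at most $I(X_i;X_j)$. So with probability at least $1/2$, this happens for at most $n^{1-\xi/2}$ pairs $(i,j)$. In that case $X(G)\cup X(G')$ spans at most $Ck$ edges of $F$, and so $G$ and $G'$ are $(C+1)$-linked. The rest of Step 4 gives the same contradiction with Theorem~\ref{thm:ogp}.
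\end{proof}

\end{document}
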